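\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Infinite tricolor paths and Brownian motion in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In tricolor percolation, the cells of the tessellation of $\R^3$ by truncated octahedra are colored independently with three colors. The edges along which all three colors meet form loops and, possibly, infinite paths. Sheffield and Yadin asked whether infinite paths exist, whether there are infinitely many, and whether they scale to Brownian motion.

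We show that a positive answer to the second question implies a positive answer to the third. For every color distribution that produces infinitely many infinite paths, the infinite path through a given edge converges to standard three-dimensional Brownian motion, with a normalization of the form $n^{1/2+o(1)}$. Convergence also holds for almost every fixed coloring, once the starting edge is randomized on a negligible scale. The proof uses no small parameter and assumes no quantitative estimate. The existence of infinite paths remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of the model}

Let $\Lat = 2\Z^3 \cup (2\Z^3+(1,1,1))$. The Voronoi cells of $\Lat$ are truncated octahedra, and we identify each cell with its center. Fix a probability vector $p=(p_1,p_2,p_3)$. Under $\Pp=\Pp_p$ the cells receive independent colors $\sigma(v)\in\{1,2,3\}$ with law $p$. Three cells meet along each edge of the tessellation, and the edge is \emph{tricolor} if their colors are distinct.

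The following description of the tricolor paths will be convenient. An \emph{arrow} is an ordered triple $e=(v_1,v_2,v_3)$ of mutually adjacent cells. Its \emph{position} is $x(e)=v_1$, and it is \emph{open} if $\sigma(v_i)=i$ for each $i$. Thus open arrows correspond to tricolor edges. Exactly two cells are adjacent to all three cells of $e$. The \emph{head} $e^+$ is the one with $\det(v_2-v_1,v_3-v_1,e^+-v_1)>0$, and the other is the \emph{tail} $e^-$. The \emph{successor} of an open arrow is obtained by substituting $e^+$ for the cell of $e$ that has the same color. Doing the same with $e^-$ gives the inverse operation. The \emph{tricolor paths} are the orbits of this bijection, and each is a finite loop or is infinite in both directions.

The model comes from the theory of cosmic strings \cite{VV,SF}, and it is a lattice version of the vortex lines of a random complex field with short-range correlations. Simulations indicate that for $p$ near $(1/3,1/3,1/3)$ infinite paths are abundant and Brownian; see the survey of Nahum and Chalker \cite{NC}. Sheffield and Yadin \cite{SY} began the rigorous study. They proved that for some $p$, tricolor paths cross annuli of every size with probability bounded below. They also introduced the following term.

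\begin{dfn}
The vector $p$ lies in the \emph{many-path phase} if there are $\Pp_p$-a.s.\ infinitely many infinite tricolor paths.
\end{dfn}

It is suggested in \cite[Section 1.3]{SY} that the many-path phase is the whole interior of the region where large annuli are crossed, and it is asked whether the infinite paths in that region scale to Brownian motion.

The difficulty is that a tricolor path remembers the color of every cell it has met, and in three dimensions one expects it to meet its own past at all scales. The same difficulty arises in other models of loops in an independent environment. For the interchange process at large times, Elboim and Sly \cite{ES} proved that there are infinite, diffusive cycles in dimension $d\ge5$, and Klippel \cite{Kl} recently proved that there are infinite cycles for $d\geq3$. For the Lorentz mirror model at low density in $d\ge4$, Elboim, Gloria and Hern\'andez \cite{EGH} proved diffusive behavior up to superpolynomial times. Each of these works relies on a parameter that makes the path close to a random walk at some initial scale. Tricolor percolation has no such parameter.

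\subsection{New results}

Choose $e_0$ uniformly among the $72$ arrows with position $0$, independently of $\sigma$. Let $\bP$ be the law of $(\sigma,e_0)$ conditioned on $e_0$ lying on an infinite path. Write $(e_n)_{n\in\Z}$ for this path and $X_n=x(e_n)$, interpolated linearly between integer times. Put
$$s_n^2=\tfrac13\,\bE\|X_n\|^2 ,$$
where $\|\cdot\|$ is the Euclidean norm. Our main result is the following.

\begin{thm}\label{thm:main}
Let $p$ lie in the many-path phase. Under $\bP$, the process $(X_{nt}/s_n)_{t\ge0}$ converges in law, for the locally uniform topology, to standard Brownian motion in $\R^3$. Moreover $s_n^2/n$ is slowly varying, so that $s_n=n^{1/2+o(1)}$.
\end{thm}

So the Brownian behavior is forced by the mere number of infinite paths. In particular, no $p$ can have infinitely many infinite paths with an anomalous scaling exponent, not even a critical $p$.

Once the coloring is fixed, the path from a given arrow is deterministic. However, it is enough to randomize the starting arrow over a distance much smaller than $s_n$.

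\begin{thm}\label{thm:quenched}
Let $p$ lie in the many-path phase. For $\Pp_p$-almost every coloring the following holds. Choose $e_0$ uniformly among the arrows within distance $n^{2/5}$ of the origin that lie on infinite paths. Then $(X_{nt}/s_n)_{t\geq0}$ converges in law to standard Brownian motion as $n\to\infty$.
\end{thm}

Here and below, distance means graph distance in $\Lat$, which we write as $|v-w|$.

Both theorems follow from two intermediate results. Let $T$ be the map that replaces $e_0$ by $e_1$ and translates the configuration by $-X_1$. By the mass transport principle \cite{BLPS}, $T$ preserves $\bP$. Call a sequence of complex functions $f_n(\sigma,e_0)$ \emph{slow} if it is uniformly bounded and $\|f_n\circ T-f_n\|_\infty\to0$. An example is $\exp(\mathrm{i}\,k_n\cdot X_{m_n})$, where $k_n\to0$ and the times $m_n$ are arbitrary.

\begin{thm}\label{thm:mixing}
Let $p$ lie in the many-path phase. Then $T$ is ergodic. If $f_n^-$ and $f_n^+$ are slow sequences of functions of $(X_j)_{j\le0}$ and $(X_j)_{j\ge0}$ respectively, then
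$$\bE[f_n^-f_n^+]-\bE f_n^-\,\bE f_n^+\to0 .$$
\end{thm}

This says that any scaling limit has independent increments. It leaves room for a limit with jumps, such as a stable process, and the next result removes that possibility. Let $D_n=\max_{0\le j\le n}|X_j|$, and let $R_n$ be the least integer with $\bP(D_n>R_n)\le1/10$.

\begin{thm}\label{thm:tail}
Let $p$ lie in the many-path phase. There are $c,C>0$ such that for all $n,k\ge1$,
$$\bP(D_n>kR_n)\le Ce^{-ck}+Ce^{-n^c}.$$
\end{thm}

\subsection{Open problems}

Our results take the many-path phase as a hypothesis, and the main question left open is still the following one from \cite{SY}.

\begin{ques}
Is the many-path phase non-empty? Does it contain $(1/3,1/3,1/3)$?
\end{ques}

Our argument averages over many paths, so it says nothing when there are only finitely many.

\begin{ques}
Does the existence of one infinite path imply the existence of infinitely many?
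\end{ques}

Finally, Theorem \ref{thm:mixing} comes with no rate. For this reason we do not identify the slowly varying factor in Theorem \ref{thm:main}.

\begin{ques}
Does $s_n^2/n$ converge to a positive finite constant? Is the many-path phase an open set?
\end{ques}

\subsection{Reconnection interpretation}

We outline the proof. Suppose that $g$ infinite paths pass through a ball. By recoloring the ball we can attach almost any of the $g$ pasts to almost any of the $g$ futures. So if a past were correlated with its own future, it would be correlated with nearly all $g$ of them. This is impossible for large $g$, because each cell is used by a bounded number of paths. Indeed, we show that a sum of bounded functions of $g$ distinct paths has variance $O(g)$, however long the paths are and however often they touch. This gives Theorem \ref{thm:mixing}.

That theorem describes typical stretches of a path, whereas a jump would come from a very rare stretch. To deal with rare stretches, we first show that a typical stretch of length $\ell$ touches at least of order $\ell^{1/10}$ different long strands. With so many strands, the failure probabilities become stretched exponentially small. Now, each time a path reaches a record height it faces an unexplored half-space. At a polynomial cost we can make it follow a typical stretch there, and then reconnect it to one of the strands which that stretch touches. There are so many record heights that a martingale argument absorbs the polynomial cost.

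The use of local recolorings is in the tradition of Kesten's pattern theorem \cite{Ke} and of the indistinguishability theorem of Lyons and Schramm \cite{LS}. For the interchange process, indistinguishability of infinite cycles was proved by El Alami, Pete and Tim\'ar (see \cite[Lemma 5.4]{Kl}). Our count of strands is modeled on the local entropy averages of Hochman and Shmerkin \cite{HS}.

\section{Proofs}

Throughout, $p$ lies in the many-path phase, so each $p_i$ is positive. We use the vectors
$$u_1=(1,1,-1),\quad u_2=(1,-1,1),\quad u_3=(-1,1,1),\quad u_4=(-1,-1,-1),$$
which generate $\Lat$ and sum to zero. The $14$ neighbors of $0$ are the sums $u_A=\sum_{i\in A}u_i$ over non-empty proper subsets $A$ of $\{1,2,3,4\}$. For $x=\sum n_iu_i\in\R^3$ define the twelve \emph{height functions} $h_{ij}(x)=n_i-n_j$, where $i\ne j$. The norm $|x|=\max h_{ij}(x)$ extends the graph distance. Unless we say otherwise, \emph{height} means $h=h_{14}$.

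The $24$ rotations of the cube preserve $\bP$, act irreducibly on $\R^3$, and permute the height functions transitively. An infinite path never repeats an arrow, so
\begin{equation}\label{eq:trivial}
cn^{1/3}\le D_n\le n\qquad\text{for all large }n.
\end{equation}

\subsection{Two tools}

Consider independent variables $\sigma=(\sigma(v))_{v\in V}$, with $V$ finite and each variable taking finitely many values. A \emph{stopping set} is a map $\sigma\mapsto S(\sigma)\subset V$ such that $S(\sigma')=S(\sigma)$ whenever $\sigma'=\sigma$ on $S(\sigma)$. A function $f$ is \emph{determined by $S$} if also $f(\sigma')=f(\sigma)$ for all such $\sigma'$. The set of cells read by an adaptive exploration is a stopping set, and a union of stopping sets is a stopping set.

\begin{lem}\label{lem:var}
Let $S_1,\dots,S_m$ be stopping sets such that, for every $\sigma$, each $v\in V$ belongs to at most $k$ of them. If $f_i$ is a real function determined by $S_i$, then
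$$\Var\sum_i f_i\le4k^2\sum_i\Var f_i .$$
\end{lem}

For non-random sets this follows from Finner's inequality \cite{Fi}. For decision trees, concentration bounds that depend on the depth are given in \cite{BIL}. Klippel \cite[Lemma 2.1]{Kl} proves a related entropy inequality for paths through independent two-way switches. We need general explorations and no dependence on their size, and we give a direct proof. It combines a spectral argument, in the spirit of \cite{SS}, with the use of Markov's inequality for polynomials as in \cite{NS}.

\begin{proof}
Let $\Delta_v\varphi$ be $\varphi$ minus its average over $\sigma(v)$. The $\Delta_v$ are commuting orthogonal projections of $L^2$, and $\Delta=\sum_v\Delta_v$ is invertible on functions of mean zero. Put $f=\sum_i(f_i-\E f_i)$ and $\varphi=\Delta^{-1}f$. For a stopping set $S$ define
$$L_S=\sum_v\one\{v\notin S\}\,\Delta_v\varphi .$$
The sets $\{\sigma':\sigma'=\sigma\text{ on }S(\sigma)\}$ form a partition. If $B$ is one of its parts, then $\one_B$ does not depend on the coordinates outside the corresponding value of $S$. Hence $\E[\one_BL_S]=0$, and for $v,w$ outside that set,
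$$\E[\one_B\,\Delta_v\varphi\,\Delta_w\varphi]=\E[\one_B(\Delta_v\Delta_w\varphi)^2].$$
Summing over $v,w$ and $B$ gives
\begin{equation}\label{eq:LS}
\|L_S\|_2^2\le\sum_{v,w}\|\Delta_v\Delta_w\varphi\|_2^2=\|\Delta\varphi\|_2^2=\|f\|_2^2 .
\end{equation}

Let $P_i$ be conditional expectation given the partition of $S_i$. Since $P_iL_{S_i}=0$, we obtain
$$\|P_if\|_2^2\le\|f-L_{S_i}\|_2^2\le2\langle f,f-L_{S_i}\rangle=2\Big\langle f,\sum_v\one\{v\in S_i\}\Delta_v\varphi\Big\rangle .$$
Let $c_v(\sigma)\le k$ be the number of sets $S_i$ that contain $v$, and consider
$$q(t)=\Big\langle f,\sum_v(1-t)^{c_v}\Delta_v\varphi\Big\rangle ,$$
a polynomial of degree at most $k$. We have just shown that $\sum_i\|P_if\|_2^2\le-2q'(0)$.

For $t\in[0,1]$, select each index $i$ independently with probability $t$, and let $S$ be the union of the selected $S_i$. Then $q(t)$ is the average of $\langle f,L_S\rangle$ over the selection, so $|q(t)|\le\|f\|_2^2$ by \eqref{eq:LS}. Markov's inequality states that a polynomial of degree at most $k$ satisfies $\max_{[0,1]}|q'|\le2k^2\max_{[0,1]}|q|$. Thus $\sum_i\|P_if\|_2^2\le4k^2\|f\|_2^2$, and
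\[
\|f\|_2^2=\sum_i\langle P_if,f_i-\E f_i\rangle\le2k\|f\|_2\Big(\sum_i\Var f_i\Big)^{1/2}.\qedhere
\]
\end{proof}

Let $E$ be a finite set of arrows and let $m\ge1$. An arrow $e\in E$ is an \emph{$m$-leader} if it is open and none of the $m$ arrows preceding it lies in $E$. Its \emph{$m$-run} is the piece of path that starts at $e$ and ends as soon as it has traversed $m$ consecutive arrows outside $E$. Distinct runs are disjoint.

\begin{lem}\label{lem:paths}
There is an absolute constant $C$ such that the following hold under every product measure on colorings.
\begin{enumerate}[(i)]
\item Let $\phi$ be a measurable function of an infinite path, with $|\phi|\le1$. Then $\Var\sum_\gamma\phi(\gamma)\le C\,\E\sum_\gamma|\phi(\gamma)|$, where $\gamma$ ranges over the infinite paths containing an arrow of $E$.
\item Let $\phi$ be a function of a finite path, with $0\le\phi\le1$, and let $Z$ be its sum over the $m$-runs. If $Z\le B$ for every coloring, where $B\ge1$, then
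$$\Pp\big(|Z-\E Z|>Cj\sqrt B\big)\le4^{-j}\qquad(j=1,2,\dots).$$
\end{enumerate}
\end{lem}

\begin{proof}
For (ii), explore from each $e\in E$ as follows. Check that $e$ is open. If so, follow its path backwards for $m$ steps or until an arrow of $E$ is reached. If $e$ is a leader, read its run. Each arrow is visited by a bounded number of these explorations, so each cell is read by at most $k_0$ of them, with $k_0$ absolute. Lemma \ref{lem:var} gives $\Var Z\le4k_0^2\,\E Z\le\beta^2$, where $\beta=2k_0\sqrt B$.

This bound persists after conditioning on the colors of any set of cells. Reveal the finitely many relevant cells one at a time and consider the Doob martingale of $Z$. Its increments are at most $k_0\le\beta$ in absolute value. By the maximal inequality, after any stopping time it moves by more than $2\beta$ with conditional probability at most $1/4$. Hence $\Pp(|Z-\E Z|>3j\beta)\le4^{-j}$.

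For (i), use the same backward explorations, but let each leader $e$ read the next $m$ arrows only. Let it output the conditional expectation of $\phi(\gamma_e)\one\{\gamma_e\text{ is infinite}\}$ given the $m$ arrows on either side of $e$, where $\gamma_e$ is its path. Non-leaders output $0$. Again each cell is read a bounded number of times. As $m\to\infty$, the output of $e$ converges a.s.\ to $\phi(\gamma_e)$ if $e$ is the first arrow of $E$ on an infinite path, and to $0$ otherwise. Apply Lemma \ref{lem:var} to real and imaginary parts and pass to the limit.
\end{proof}

The second tool is geometric. Let $Q=Q_r(z)=\{v\in\Lat:|v-z|\le r\}$. An arrow whose three cells lie outside $Q$ is an \emph{entrance} of $Q$ if its head is in $Q$, and an \emph{exit} if its tail is in $Q$. The six cells $z+r(u_i+u_j)$, $i\neq j$, are the \emph{tips} of $Q$. Put $K=30$. An entrance $a$ and an exit $b$ are \emph{linked} if $|a^+-b^-|\ge K$ and neither $a^+$ nor $b^-$ is a tip.

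\begin{lem}\label{lem:link}
If $a$ and $b$ are linked, then there is a coloring of $Q$ with the following property. Whenever $a$ and $b$ are open, the path from $a$ reaches $b$ using only cells of $a$, $b$ and $Q$.
\end{lem}

We prove this in Appendix \ref{app}. For each linked pair we fix one such \emph{linking coloring}.

\subsection{Proof of Theorem \ref{thm:mixing}}

An infinite path that uses a cell of $Q$ does so only finitely often. We call its first entrance an \emph{arrival} and its last exit a \emph{departure}. An open entrance is an arrival exactly when its past uses no cell of $Q$. Thus the event $I_a$ that $a$ is an arrival, and the past of $a$ on that event, are determined by the colors outside $Q$. The same holds for the event $O_b$ that $b$ is a departure, and for the future of $b$.

Take $Q=Q_r(0)$. Let $G$ be the number of infinite paths that use a cell of $Q$, and let $g=\E G$. By hypothesis $G\to\infty$ a.s.\ as $r\to\infty$, and so $g\to\infty$. Of the $G^2$ pairs made of an arrival and a departure, at most $CG$ are not linked, with $C$ absolute.

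\begin{proof}[Proof of ergodicity]
Suppose that $T$ is not ergodic. Then some bounded function of $e_0$ and of finitely many colors has a non-constant ergodic average. A.s., on every infinite path, its forward and backward averages exist and agree. Comparing this average with a suitable threshold divides the infinite paths into two types. Both types occur with positive probability, and hence a.s., since $\Pp$ is ergodic under translations.

With probability at least $p_1^{84}$, whatever the value of $r$, all cells outside $Q$ that are adjacent to a tip have color $1$. In that case no tip is the head of an arrival or the tail of a departure. As $r\to\infty$, with probability tending to one, both types visit $Q$ and $G$ exceeds any given constant. So for large $r$ all these events occur together with positive probability. When they do, an arrival of the less numerous type is linked to some departure of the other type, since only boundedly many exits are close to it.

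Hence there is a fixed linked pair $(a,b)$ such that, with positive probability, $a$ is an arrival, $b$ is a departure, and the backward average from $a$ differs from the forward average from $b$. This event does not depend on the colors in $Q$, which affect only finitely many terms of the averages. With positive probability, then, $Q$ also has the linking coloring. This produces an infinite path whose two averages differ, a contradiction.
\end{proof}

If $f_n$ is slow and $\psi$ is bounded, then $\bE[\psi f_n]-\bE[(\psi\circ T^j)f_n]\to0$ for each $j$. Averaging over $j$ and applying the ergodic theorem to $\psi$ gives $\bE[\psi f_n]-\bE\psi\,\bE f_n\to0$. Write $f_n(a)$ for the value of $f_n$ in the configuration seen from the arrow $a$. It follows that, for any fixed arrow $a$ and any fixed event $B$ on which $a$ lies on an infinite path,
\begin{equation}\label{eq:slow}
\E[\one_Bf_n(a)]-\Pp(B)\,\bE f_n\to0 .
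\end{equation}

\begin{proof}[Proof of asymptotic independence]
We may assume that $|f_n^\pm|\le1$ and $\bE f_n^+=0$. Fix $r$ and a linked pair $(a,b)$. Apply \eqref{eq:slow} to the slow sequence $f_n^-f_n^+$, and to the event that $I_a\cap O_b$ holds and $Q$ has the linking coloring. On this event $b$ comes a bounded number of steps after $a$, so $f_n^+(a)-f_n^+(b)\to0$ uniformly. After replacing $f_n^+(a)$ by $f_n^+(b)$, the colors in $Q$ are independent of all the other factors. Dividing by the probability of the linking coloring, we obtain
$$\E\big[\one_{I_a\cap O_b}f_n^-(a)f_n^+(b)\big]-\Pp(I_a\cap O_b)\,\bE[f_n^-f_n^+]\to0 .$$

Let $H_n$ be the sum of $f_n^+(b)$ over all departures $b$. Summing over the linked pairs gives
$$\E[G^2]\,\big|\bE[f_n^-f_n^+]\big|\le\E\big[G|H_n|\big]+Cg+o(1).$$
By \eqref{eq:slow} we have $\E H_n\to0$, and by Lemma \ref{lem:paths}(i) we have $\Var H_n\le Cg$. Since $\E G^2\ge g^2$, the Cauchy--Schwarz inequality yields
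$$\limsup_{n\to\infty}\big|\bE[f_n^-f_n^+]\big|\le Cg^{-1/2}+Cg^{-1}.$$
Now let $r\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}}

The proof has three parts. We show that a path spreads out in all three dimensions, we deduce that two paths which touch typically do not touch often, and we use this to redirect a path at record heights.

Fix $\eps\in(0,1/2)$, and let $\rho(n)$ be the least integer $\rho\geq 0$ with
$$\frac1n\sum_{0\le j<n}\bP(|X_j|>\rho)\le\eps .$$
Since a path does not repeat arrows, $\rho(n)\to\infty$.

\begin{lem}\label{lem:spread}
There is an absolute constant $C$ such that for each integer $i\ge1$,
$$\limsup_{n\to\infty}\ \sup_{|m|\ge in}\ \sup_{y\in\R^3}\ \bP\big(|X_m-y|\le\rho(n)\big)\le C(\eps i)^{-3/2}.$$
\end{lem}

\begin{proof}
By stationarity we may take $m>0$. Write $\rho=\rho(n)$ and $\chi_m(k)=\bE\exp(\mathrm{i}\,k\cdot X_m)$. Esseen's concentration inequality \cite[Lemma 7.17]{TV} bounds the probability in question by
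$$C\rho^3\int_{\|k\|\le1/\rho}|\chi_m(k)|\,dk .$$
By Theorem \ref{thm:mixing}, $\chi_{m+m'}(k)-\chi_m(k)\chi_{m'}(k)\to0$ as $k\to0$, uniformly in $m,m'\ge0$. Choose $j<n$ with $\bP(|X_j|\ge\rho)>\eps$. On the domain of integration, $|\chi_m|\le|\chi_j|^i+o(1)$.

Let $Y$ be the difference of two independent copies of $X_j$. Then
$$|\chi_j(k)|^i\le\exp\big(-\tfrac i2\,\E[1-\cos(k\cdot Y)]\big).$$
The $24$ rotations of a vector $y$ sum to zero, so for any $y'$ one of them is at Euclidean distance at least $\|y\|\ge|y|$ from $y'$. Hence $\|Y\|\ge\rho$ with probability at least $\eps/24$. By irreducibility and compactness, each $y\neq0$ has three rotations $y_1,y_2,y_3$ with $|\det(y_1,y_2,y_3)|\ge c\|y\|^3$. Using the rotation invariance of $Y$ and Jensen's inequality, we bound $|\chi_j(k)|^i$ by an average, over vectors $y$ with $\|y\|\ge\rho$, of
$$\exp\Big(-c\,\eps i\sum_{l=1}^3\big(1-\cos(k\cdot y_l)\big)\Big).$$
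In the variables $k\cdot y_l$, the domain of integration meets at most $C(\|y\|/\rho)^3$ periods of this function, and the integral over one period is at most $C(\eps i)^{-3/2}$. Dividing by the determinant, the integral in $k$ is at most $C\rho^{-3}(\eps i)^{-3/2}$.
\end{proof}

Fix a radius $r$. A \emph{contact} is a triple $(z,a,b)$, where $a$ is an arrival and $b$ is a departure of $Q_r(z)$. They need not be on the same path. The law $\mu$ of a typical contact is defined by
$$\mu[f]=\frac1{\E G^2}\ \E\sum_{\text{contacts }(0,a,b)}f(\sigma,a,b).$$
By \eqref{eq:slow}, for every slow sequence,
\begin{equation}\label{eq:mu}
\mu[f_n(a)]-\bE f_n\to0\qquad\text{and}\qquad\mu[f_n(b)]-\bE f_n\to0 .
\end{equation}
Given a contact $(z,a,b)$, let $N(\ell,\ell')$ be the number of contacts $(z',a',b')$ such that $a'$ is at most $\ell$ steps from $a$ along the path of $a$, and $b'$ is at most $\ell'$ steps from $b$ along the path of $b$.

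\begin{prop}\label{prop:contacts}
Let $A\ge1$. If $r$ is large enough, then for all large $\ell$,
$$\mu\big(N(\ell,\ell^A)\le\ell^{9/10}\big)\ge1/3 .$$
\end{prop}

\begin{proof}
We will choose a small $\eps$ and then a large integer $M$, both depending only on $A$. We take any $r$ with $g\ge M^2$. Constants $C_\eps$ depend only on $\eps$. Write $\rho_j=\rho(M^j)$.

\emph{Step 1: nested classes of contacts.}
Cut each infinite path into nested \emph{blocks}, those of level $j\geq0$ having $M^j$ consecutive arrows, with uniformly random offsets. Do this independently for different paths, and twice independently for each path: once for use with arrivals, and once for use with departures. We include this randomness in $\mu$.

Fix $J\geq0$. Two contacts are in the same \emph{$j$-class} if their departures lie in the same block of level $j$, and their arrivals lie in the same block of level $\min(j,J)$. Let $N_j$ be the size of the $j$-class of a contact. Then $N_0$ is bounded in terms of $r$, and each $(j+1)$-class is a union of at most $M^2$ classes of level $j$.

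Call a contact \emph{$j$-regular} if each of $a$ and $b$ is within distance $2\rho_j$ of the first arrow of its block of level $j$. Apply \eqref{eq:mu} to a Lipschitz function of $|X_{-m}|/\rho_j$, averaged over $0\le m<M^j$. By the definition of $\rho_j$, the $\mu$-probability of not being $j$-regular is at most $3\eps$ for large $j$.

Let $V_j$ be the number of $j$-classes within the $(j+1)$-class that contain a $j$-regular contact, and let $\one_{\mathrm{reg}}$ be the indicator of $j$-regularity. The two functions
$$\one_{\mathrm{reg}}\frac{N_{j+1}}{V_jN_j}\qquad\text{and}\qquad\frac{N_{j+1}}{M^2N_j}$$
have average at most $1$ over every $(j+1)$-class. By mass transport their $\mu$-expectations are at most $1$. We apply $\log t\le t$ to the first function at regular contacts and to the second at the others. Together with Jensen's inequality this gives, for large $j$,
\begin{equation}\label{eq:entropy}
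\mu\Big[\log\frac{N_{j+1}}{N_j}\Big]\le2+\log\big(1+\mu[\one_{\mathrm{reg}}V_j]\big)+6\eps\log M .
\end{equation}
For every $j$, the left side is at most $2\log M$.

\emph{Step 2: few classes are occupied.}
We claim that once $j$ exceeds a threshold independent of $J$,
\begin{equation}\label{eq:V}
\mu[\one_{\mathrm{reg}}V_j]\le\begin{cases}C_\eps M^{1/2}&\text{if }j<J,\\ C_\eps&\text{if }j\ge J.\end{cases}
\end{equation}
Let $a_m$ and $b_m$ denote the arrows $m$ steps after $a$ and $b$. Condition on the offsets of $a$ and $b$ in their blocks of level $j$, which are independent of $(\sigma,a,b)$. For $|l|<M$, the $l$-th block after that of $a$ starts at an arrow $a_m$ with $|m|\ge(|l|-1)M^j$. In the same way the $l'$-th block after that of $b$ starts at an arrow $b_{m'}$.

Suppose first that $j<J$. If these two blocks carry a regular contact, then
\begin{equation}\label{eq:near}
|x(a_m)-x(b_{m'})|\le4\rho_j+2r+2\le5\rho_j .
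\end{equation}
Partition $\R^3$ into cubes $q$ of side $\rho_j$, and let $Z_q$ count the arrivals $a$ of $Q_r(0)$ with $x(a_m)\in q$. Apply \eqref{eq:slow} to a Lipschitz majorant of $\one\{X_m\in q\}$ and use Lemma \ref{lem:spread}. For large $j$ this gives $\E Z_q\le C_\eps g(1+|l|)^{-3/2}$. The bound is uniform in $q$ and $m$, since \eqref{eq:slow} holds for every slow sequence. We also have $\sum_q\E Z_q=g$. So by Lemma \ref{lem:paths}(i) and the choice $g\ge M^2$,
$$\sum_q\E Z_q^2\le\sum_q(\E Z_q)^2+Cg\le C_\eps g^2(1+|l|)^{-3/2}.$$
The same bound holds for departures, with $l'$ in place of $l$. By the Cauchy--Schwarz inequality, \eqref{eq:near} has $\mu$-probability at most $C_\eps(1+|l|)^{-3/4}(1+|l'|)^{-3/4}$. Summing over $|l|,|l'|<M$ proves the first case of \eqref{eq:V}.

Now suppose that $j\ge J$. Then all arrivals in the $(j+1)$-class lie in one block of level $j$, and its $j$-classes are indexed by $l'$ alone. If $(0,a,b)$ is regular and the class indexed by $l'$ contains a regular contact, then $|x(b_{m'})|\le8\rho_j$. By \eqref{eq:mu} and Lemma \ref{lem:spread}, this has $\mu$-probability at most $C_\eps(1+|l'|)^{-3/2}$. Summing over $l'$ proves the second case.

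\emph{Step 3: summing over scales.}
Let $J$ and $J'$ be the least integers with $M^J\ge100\ell$ and $M^{J'}\ge100\ell^A$. By \eqref{eq:entropy} and \eqref{eq:V}, as $\ell\to\infty$,
$$\mu[\log N_{J'}]\le\Big(\frac12+6A\eps+\frac{AC_\eps}{\log M}\Big)\log\ell+O(1).$$
Choose $\eps$, and then $M$, so that the bracket is at most $0.54$. Since $N_{J'}\ge1$, it follows that $\mu(N_{J'}>\ell^{9/10})\le0.6+o(1)$. Except with probability $0.04$, the level $J$ block of $a$ and the level $J'$ block of $b$ contain the two windows in the definition of $N(\ell,\ell^A)$. In that case $N(\ell,\ell^A)\le N_{J'}$, which completes the proof.
\end{proof}

From now on we fix $r$ so large that Proposition \ref{prop:contacts} holds with $A=102$, and that $a$ and $b$ are linked with $\mu$-probability at least $0.99$. Constants may depend on $p$ and $r$. For large $n$ put
$$R=R_n,\qquad\ell=\lfloor n^{1/100}\rfloor,\qquad W=C_1\ell^3,$$
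where $C_1$ is a large integer constant. Let $\F_t$ be generated by the colors of the cells of height less than $t$. An arrow \emph{rises to $t$} if its three cells have height $t-1$ and its head has height $t$.

\begin{prop}\label{prop:steer}
There is $c_0>0$ such that the following holds for large $n$. Let $a$ be an arrow that rises to $t$. Let $S_a$ be the event that $a$ is open and the $n$ arrows after $a$ all have heads of height at most $t+W+2R+1$. Then there are an $\F_{t+W}$-measurable function $\xi_a$ and an event $B_a\in\F_t$ with
$$0\le\xi_a\le C\ell^{12},\qquad\E[\xi_a\mid\F_t]=1,\qquad\Pp(B_a)\le C\exp(-c\ell^{1/20}),$$
such that $\E[\xi_a\one_{S_a}\mid\F_t]\ge c_0$ whenever $a$ is open and $B_a$ does not occur.
\end{prop}

\begin{proof}
\emph{Step 1: bridges and options.}
A \emph{bridge} is a finite sequence $\Gamma$ of arrows that is a piece of path in some coloring, and all of whose cells are higher than the tail of its first arrow. We say that $\Gamma$ is open if all its arrows are. An \emph{option} for $\Gamma$ is a pair $(z,b)$ such that:
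\begin{itemize}
\item all cells of $Q_r(z)$ are higher than that tail;
\item one of the last $\ell$ arrows of $\Gamma$, called $a_z$, is an entrance of $Q_r(z)$, and no earlier arrow of $\Gamma$ uses a cell of $Q_r(z)$;
\item $b$ is an exit of $Q_r(z)$ that is linked to $a_z$.
\end{itemize}
There are at most $C\ell$ options. An option is \emph{successful} if $b$ is open, and the next $n$ arrows use no cell of $Q_r(z)$ and have positions within distance $2R$ of $x(b)$. Success does not depend on the colors in $Q_r(z)$.

Let $E$ be the set of exits that appear in options. Define
$$Z_\Gamma=\sum_{n\text{-runs of }E}\min\Big(1,\ \ell^{-9/10}\,\#\{\text{successful options whose exit lies in the run}\}\Big).$$
Each summand is a function of the run, since a run contains the $n$ arrows following each of its arrows in $E$. For every coloring,
\begin{equation}\label{eq:Z}
\ell^{9/10}Z_\Gamma\le\#\{\text{successful options}\}\le C\ell .
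\end{equation}

\emph{Step 2: a supply of good bridges.}
We claim that there is a family $\mathcal G$ of bridges, all with the same first arrow and the same length, this length being at most $C\ell^3$, such that
\begin{equation}\label{eq:family}
\sum_{\Gamma\in\mathcal G}\Pp(\Gamma\text{ open})\ge c\ell^{-3},\qquad\E[Z_\Gamma\mid\Gamma\text{ open}]\ge2c_1\ell^{1/10}\quad\text{for }\Gamma\in\mathcal G ,
\end{equation}
for some constant $c_1>0$.

Call a contact \emph{good} if its arrival and departure are linked, the $n$ arrows after the departure stay within distance $2R$ of it, and $N(\ell,\ell^{102})\le\ell^{9/10}$. The second condition has $\mu$-probability at least $0.9-o(1)$, by \eqref{eq:mu} applied to a Lipschitz function of $D_n/R$. By Proposition \ref{prop:contacts}, therefore, $\mu(\text{good})\ge1/5$ for large $n$. Under $\bP$, let $Y$ count the good contacts whose arrival is one of $e_1,\dots,e_\ell$. By mass transport, $\bE Y\ge c\ell$.

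Put $w=\ell+2r+10$. One of the $Cw^3$ arrows preceding $e_0$ has a cell $v$ with $|v|>w$, and then $h_{ij}(v)<-w$ for some $i,j$. Let $B$ be the event that this happens for the height function $h$. By rotation invariance, $\bE[Y\one_B]\ge\bE Y/12$. On $B$, find the last arrow before $e_0$ with a cell of height less than $-w$, and let $\Gamma$ run from its successor to $e_\ell$. This is a bridge of length at most $C\ell^3$.

The contacts counted by $Y$ give distinct successful options for $\Gamma$. Their departures lie on infinite paths, and hence in runs. A run has at most $|E|(n+1)\le\ell^{102}$ arrows. By the third condition for a good contact, no run contains the departures of more than $\ell^{9/10}$ of these contacts. Thus $Z_\Gamma\ge\ell^{-9/10}Y$ on $B$. Summing over the possible values of $\Gamma$, we get
$$\sum_\Gamma\Pp(\Gamma\text{ open})\,\E[Z_\Gamma\mid\Gamma\text{ open}]\ge c\ell^{1/10}.$$
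Here $\sum_\Gamma\Pp(\Gamma\text{ open})\le72$, because $\sigma$ and $e_0$ determine $\Gamma$. Also $Z_\Gamma\le C\ell^{1/10}$ by \eqref{eq:Z}. So for small $c_1$, the bridges that satisfy the second inequality in \eqref{eq:family} contribute at least a positive constant to $\sum_\Gamma\Pp(\Gamma\text{ open})$. Translate each of them so that its first arrow has tail $0$; they remain distinct. There are now at most $C\ell^3$ choices for the first arrow and the length, and the best choice gives \eqref{eq:family}.

Lemma \ref{lem:paths}(ii), applied to the product measure $\Pp(\,\cdot\mid\Gamma\text{ open})$, shows that for $\Gamma\in\mathcal G$,
\begin{equation}\label{eq:Zsmall}
\Pp\big(Z_\Gamma<c_1\ell^{1/10}\mid\Gamma\text{ open}\big)\le C\exp(-c\ell^{1/20}).
\end{equation}

\emph{Step 3: redirecting the path.}
Let $y=a^++Ku_1$. The ball $Q_K(y)$ lies between heights $t$ and $t+2K$, and $a$ is an entrance of it. Translate $\mathcal G$ so that the common first arrow has tail $y+Ku_1$. That arrow is then an exit of $Q_K(y)$ linked to $a$, and the bridges lie above this ball. Color the cells of height at least $t$ as follows.
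\begin{enumerate}
\item Give $Q_K(y)$ the linking coloring.
\item Choose $\Gamma\in\mathcal G$ with probability proportional to $\Pp(\Gamma\text{ open})$, and color its cells so that it is open. Color all remaining cells independently with law $p$.
\item Choose an option $(z,b)$ for $\Gamma$ uniformly, and recolor $Q_r(z)$ with the linking coloring of $(a_z,b)$.
\end{enumerate}
Let $\xi_a$ be the density of the result with respect to the product measure.

The events $\{\Gamma\text{ open}\}$, $\Gamma\in\mathcal G$, are disjoint, so by \eqref{eq:family} the density after the second stage is at most $C\ell^3$. In the third stage there are at most $C\ell^9$ possibilities for the ball and its new coloring, and each contributes at most $C\ell^3$ to the density. Hence $\xi_a\le C\ell^{12}$. If $C_1$ is large, every cell that is prescribed or recolored has height less than $t+W$, and so does every exit in an option. In particular $\xi_a$ depends only on colors at heights in $[t,t+W)$.

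Suppose that $a$ is open and the chosen option is successful. Then the path from $a$ crosses $Q_K(y)$, follows $\Gamma$ up to $a_z$, crosses $Q_r(z)$ to $b$, and spends the next $n$ steps within distance $2R$ of $x(b)$. So $S_a$ occurs.

Let $B_a$ be the event that, given $\F_t$, the first two stages produce $Z_\Gamma<c_1\ell^{1/10}$ with probability more than $1/2$. The first stage conditions on an event of probability bounded below. Hence \eqref{eq:Zsmall} gives the stated bound on $\Pp(B_a)$. Outside $B_a$, by \eqref{eq:Z}, the chosen option is successful with conditional probability at least $c_1/(2C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We may assume that $n$ is large. Fix an arrow $e_0$ with position $0$ and work under $\Pp$, following the path periodically if it is a loop. For $k\geq1$, let $A_k$ be the event that $e_0$ is open and one of $e_0,\dots,e_n$ has a head of height at least $4kR$. Then $A_k\in\F_{4kR}$. Put $J=\lfloor R/W\rfloor$ and $t_j=4kR+jW$, and consider the martingale
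$$U_j=\Pp(A_{k+1}^c\mid\F_{t_j}),\qquad0\le j\le J .$$

Suppose that $A_k$ occurs, and let $j<J$. If none of $e_0,\dots,e_n$ has a head of height $t_j$, then $U_j=1$. Otherwise the first such arrow $a$ is $\F_{t_j}$-measurable and rises to $t_j$. In this case $S_a$ excludes $A_{k+1}$, because $t_j+W+2R+1<4(k+1)R$. By Proposition \ref{prop:steer}, unless $B_a$ occurs,
$$c_0\le\E[\xi_aU_{j+1}\mid\F_{t_j}]\le U_j+C\ell^{12}\,\E\big[|U_{j+1}-U_j|\ \big|\ \F_{t_j}\big].$$

We integrate over $A_k$ and average over $j<J$. There are at most $Cn^3$ possible arrows $a$. Since $0\le U_j\le1$, orthogonality of the increments gives
$$\sum_{j<J}\E\big[\one_{A_k}|U_{j+1}-U_j|\big]\le J^{1/2}\,\Pp(A_k).$$
Therefore
$$\Pp(A_k\setminus A_{k+1})\ge\big(c_0-C\ell^{12}J^{-1/2}\big)\Pp(A_k)-Cn^3\exp(-c\ell^{1/20}).$$
By \eqref{eq:trivial} we have $J\ge cn^{3/10}$, so $\ell^{12}J^{-1/2}\le Cn^{-3/100}$. It follows that
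$$\Pp(A_{k+1})\le(1-c_0/2)\,\Pp(A_k)+Ce^{-n^c},$$
and by iteration $\Pp(A_k)\le Ce^{-ck}+Ce^{-n^c}$. The measure $\bP$ is obtained by conditioning on a fixed event of positive probability. A union bound over $e_0$ and the twelve height functions completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:quenched}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d_n=(\bE D_n^8)^{1/8}$. By Theorem \ref{thm:tail} and \eqref{eq:trivial}, for large $n$ we have $d_n\le CR_n$. Also $\bP(D_n\ge R_n)>1/10$. Hence
\begin{equation}\label{eq:reverse}
d_n\le C(\bE D_n^2)^{1/2}.
\end{equation}

We first show that $s_n$ is comparable to $d_n$ along a geometric sequence. By rotation invariance, $X_n$ has mean zero and covariance $s_n^2$ times the identity. Fix an integer $M$. The $M$ vectors $(X_{in}-X_{(i-1)n})/d_n$, $1\le i\le M$, have bounded eighth moments. By Theorem \ref{thm:mixing}, applied to characteristic functions, they are i.i.d.\ in every subsequential limit. Using Doob's inequality for the limit, we find that as $n\to\infty$,
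\begin{equation}\label{eq:add}
s_{Mn}^2=Ms_n^2+o(d_n^2),\qquad\bE\max_{i\le M}\|X_{in}\|^2\le12Ms_n^2+o(d_n^2).
\end{equation}
Now $D_{Mn}\le\max_{i\le M}|X_{in}|+\max_{i<M}D_n\circ T^{in}$, and the last term has $L^8$ norm at most $M^{1/8}d_n$. By \eqref{eq:reverse} there is a constant $C_0$, independent of $M$, such that for large $n$,
$$d_{Mn}\le C_0\big(M^{1/2}s_n+M^{1/8}d_n\big).$$

Fix $M$ so large that $2C_0\le M^{1/8}$ and $\delta:=M^{-3/8}<1/(4C_0)$. For large $n$ there are two cases.
\begin{itemize}
\item If $s_n\le\delta d_n$, then $d_{Mn}\le M^{1/4}d_n$.
\item If $s_n>\delta d_n$, then $d_{Mn}\le2C_0M^{1/2}s_n$, while $s_{Mn}\ge M^{1/2}s_n/2$ by \eqref{eq:add}. So $s_{Mn}>\delta d_{Mn}$.
\end{itemize}
The first case cannot hold for all large $n=M^k$, because $d_n\ge cn^{1/3}$. The second case perpetuates itself. Thus $s_{M^k}>\delta d_{M^k}$ for all large $k$, and \eqref{eq:add} gives
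\begin{equation}\label{eq:ratio}
s_{M^{k+1}}^2/s_{M^k}^2\to M .
\end{equation}

For $M^k\le n<M^{k+1}$ define $b_n=s_{M^k}(n/M^k)^{1/2}$. By \eqref{eq:ratio}, $b_n^2/n$ is slowly varying. Since $d_n$ is non-decreasing, we also have $d_m\le C(m/n)^{1/3}b_n$ for large $n$ and $1\le m\le n$. Hence
$$\bE\big\|(X_{nt}-X_{nt'})/b_n\big\|^8\le C|t-t'|^{8/3}\qquad(|t-t'|\le1).$$
By Kolmogorov's criterion the processes $(X_{nt}/b_n)_{t\geq0}$ are tight. Any subsequential limit is continuous and has stationary increments, and by Theorem \ref{thm:mixing} its increments are independent. It is invariant under the rotations of the cube. So it equals $\lambda$ times a standard Brownian motion, for some constant $\lambda\ge0$.

Pass to a further subsequence along which $M^k/n\to\tau\in[1/M,1]$. We have $\bE\|X_{M^k}/b_n\|^2\to3\tau$, and uniform integrability gives $\lambda=1$. So $X_{nt}/b_n$ converges to standard Brownian motion along the full sequence. Uniform integrability at time $1$ then gives $s_n/b_n\to1$.
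\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quenched}]
Fix an integer $\tau\geq1$ and a continuous function $\Phi:C([0,\tau],\R^3)\to[0,1]$, and put $m=\tau n$. For an open arrow $e$ that is not on a loop of length at most $m$, let $\Phi_e$ be the value of $\Phi$ on the rescaled path from $e$, translated to start at $0$. For other arrows put $\Phi_e=0$. Let $\Lambda$ be the set of arrows within distance $n^{2/5}$ of the origin, and let $\Psi_n$ be the average of $\Phi_e$ over $\Lambda$.

Let $E$ be a uniformly random subset of $\Lambda$ of size $B=\lfloor n^{1/10}\rfloor$, and let $Z$ be the sum of $\Phi_e$ over its $m$-leaders. Fix the coloring. Given that $e\in E$ and $\Phi_e\ne0$, the arrow $e$ fails to be a leader with probability at most $mB/|\Lambda|\le Cn^{-1/10}$. So the average of $Z/B$ over $E$ is within $Cn^{-1/10}$ of $\Psi_n$. For each fixed $E$, Lemma \ref{lem:paths}(ii) gives $\|Z-\E Z\|_q\le C_q\sqrt B$ for all $q<\infty$. Thus
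$$\|\Psi_n-\E\Psi_n\|_q\le C_qn^{-1/20},$$
and $\Psi_n-\E\Psi_n\to0$ a.s.\ by the Borel--Cantelli lemma.

Let $\theta>0$ be the density of arrows on infinite paths. By Theorem \ref{thm:main}, $\E\Psi_n$ converges to $\theta$ times the Wiener integral of $\Phi$. By the spatial ergodic theorem, a.s.\ the fraction of $\Lambda$ on infinite paths tends to $\theta$, and the fraction on finite loops longer than $m$ tends to $0$. Hence the average of $\Phi_e$ over the arrows of $\Lambda$ on infinite paths converges a.s.\ to the Wiener integral of $\Phi$. We conclude by taking a countable convergence-determining family of functions $\Phi$ and noting that $n^{2/5}=o(s_n)$.
\end{proof}

\appendix

\section{Routing a path through a ball}\label{app}

Here we prove Lemma \ref{lem:link}. Four mutually adjacent cells span a \emph{tetrahedron}. The tetrahedra with vertex $v$ are
$$\{v,\ v+u_\alpha,\ v+u_\alpha+u_\beta,\ v+u_\alpha+u_\beta+u_\gamma\},$$
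one for each ordering $(\alpha,\beta,\gamma,\delta)$ of $\{1,2,3,4\}$. The solid tetrahedra are the pieces into which the planes $\{h_{ij}\in\Z\}$ cut $\R^3$. Those with vertex $v$ fill the convex set $\{x:|x-v|\le1\}$.

A \emph{gallery} is a sequence of tetrahedra in which each is obtained from the previous one by dropping one cell and adding another. It is \emph{simple} if no dropped cell is ever added again. By convexity, the tetrahedra crossed by a generic line segment form a simple gallery.

Suppose that we have a simple gallery from $a\cup\{a^+\}$ to $b\cup\{b^-\}$ whose first move keeps $a^+$ and whose last move keeps $b^-$. Suppose also that it uses only cells of $a$, $b$ and $Q$. Color $a$ so that it is open. Then give each added cell, starting with $a^+$, the color of the next cell to be dropped, where $b^-$ is regarded as dropped at the very end. As the gallery is simple, each cell is colored once, and the path from $a$ follows the gallery. It ends in an arrow with the same cells and the same tail as $b$, that is, in one of the three cyclic shifts of $b$. It therefore suffices to find three such galleries that put different colorings on the cells of $b$. We may assume that $Q=Q_r(0)$.

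\emph{Entering the ball.}
Write $v=a^+=\sum n_iu_i$, so that $|v|=r$. Let $I$ and $J$ be the sets of indices at which $n_i$ is largest and smallest. For a non-empty proper subset $A$ of $\{1,2,3,4\}$,
$$|v+u_A|=r+\one\{A\cap I\ne\emptyset\}-\one\{J\subset A\}.$$
Let $(\alpha,\beta,\gamma,\delta)$ describe the tetrahedron $a\cup\{v\}$. The cells of $a$ lie outside $Q$, so $\alpha\in I$ and $\delta\in J$. Since $v$ is not a tip, we have $I=\{\alpha\}$ or $J=\{\delta\}$. In the first case move $\alpha$ to the end of the ordering, one place at a time. In the second case move $\delta$ to the front in the same way. By the displayed formula, each of the three moves drops a cell of $a$ and adds a cell of $Q$. We reach a tetrahedron $\tau_a\subset Q$ that contains $a^+$ and all the added cells. The same construction at $b$ gives a tetrahedron $\tau_b\subset Q$.

\emph{Crossing the ball.}
After permuting the $u_i$, we may assume that $h(b^-)-h(a^+)\ge K$. Let $t$ be the integer part of $(h(a^+)+h(b^-))/2$, so that $|t|\le r-14$. Define a helix of cells by
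$$w_0=tu_1,\qquad w_1=w_0-u_2,\qquad w_2=w_1-u_3,\qquad w_{j+3}=w_j+u_1 .$$
Then $h(w_j)=t+\lfloor j/3\rfloor$. The tetrahedra $H_j=\{w_j,\dots,w_{j+3}\}$, for $-1\le j\le18$, form a simple gallery in $Q$. It only adds cells of height greater than $t$, and it only drops cells of height less than $t+6$.

Join $\tau_a$ to $H_{-1}$ by a generic segment, which stays in the convex set $\{|x|\le r,\ h\le t\}$. Join $H_{18}$ to $\tau_b$ by a generic segment, which stays in $\{|x|\le r,\ h\ge t+6\}$. Both sets are unions of tetrahedra. Concatenating all five pieces gives a simple gallery of the required kind.

\emph{Adjusting the colors.}
Along the helix, the color of $w_j$ depends only on $j$ modulo $3$. Interchanging $u_2$ and $u_3$ gives a second helix, in which each $w_{3j+1}$ is replaced by $w'_{3j+1}=w_{3j}-u_3$, a cell of the same height. We can pass from the first helix to the second by replacing $w_7$ with $w_7'$, either in $H_5$ or in $H_6$. The first choice exchanges the colors of the residue classes $1$ and $2$, and the second exchanges those of the classes $1$ and $0$. We can then return to the first helix by replacing $w_{13}'$ with $w_{13}$, with the same two choices.

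All four of the resulting galleries are simple. The products of the two transpositions give the identity and both $3$-cycles. So we obtain three different colorings of the cells of $b$, which proves Lemma \ref{lem:link}.\qed

\end{document}
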